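\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsfonts,mathptmx}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\newcommand{\U}{\mathcal U}
\newcommand{\W}{\mathcal W}
\newcommand{\OO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
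\newcommand{\HH}{\mathrm H}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\sloppy

\title{Equivariant motivic spectra for arbitrary linear algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The purity and gluing theorems of Morel and Voevodsky underlie the six
operations in motivic homotopy theory, and gluing is what carries the theory
of framed motives from fields to general bases. Their equivariant forms are due
to Hoyois and require the group to be linearly reductive, which rules out $\GL_2$
over $\FF_p$ or $\ZZ$. We remove this hypothesis. Purity, gluing and the six
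operations hold for all algebraic stacks of finite type over a noetherian ring
which have affine stabilizers and the resolution property. In particular they
hold for quasi-projective actions of every flat affine group scheme of finite
type over a field or a Dedekind domain. Over a regular base the resulting theory
represents equivariant $K$-theory, without completion. The main tool is a moving
lemma for stabilizers: every such stack over $\ZZ_{(p)}$ carries a torsor under a
vector bundle whose points of characteristic $p$ have linearly reductive
stabilizers.
\end{abstract}

\maketitle

\section{Introduction}

Voevodsky's framed correspondences~\cite{V} led Garkusha and Panin~\cite{GP} to
explicit fibrant resolutions of motivic suspension spectra over a field. One of
the inputs is the theorem of Garkusha, Neshitov and Panin~\cite{GNP} on the framed
motives of the relative spheres $X\times\A^n/X\times(\A^n-0)$. The reconstruction of
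motivic spectra from framed transfers~\cite{EHKSY} was afterwards extended from
fields to all schemes by Hoyois~\cite{H3}, by means of the gluing theorem of Morel
and Voevodsky~\cite{MV}. Gluing and the purity theorem, which identifies the
quotients $Y/(Y-Z)$ with relative spheres, are also the basis of the six operations
of Voevodsky, Ayoub~\cite{Ay} and Cisinski--D\'eglise~\cite{CD}.

Any equivariant version of this theory has to begin with purity, gluing and the six
operations. Equivariant motivic homotopy categories were studied by Heller, Krishna
and {\O}stv{\ae}r~\cite{HKO}. Hoyois~\cite{H1} established all three results for
\emph{linearly reductive} groups, and Khan and Ravi~\cite{KR} extended them to
stacks that are locally quotients by such groups. (See Magen~\cite{Ma} for gluing
in other geometric settings.) In characteristic zero the hypothesis is harmless,
since every linear algebraic group embeds in $\GL_n$. In characteristic $p$, and
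hence over $\ZZ$, it is severe. It excludes every connected reductive group other
than a torus, the Borel subgroups of these groups, and all finite groups of order
divisible by $p$. For such groups one has the Borel-type theory of~\cite{KR,Ch}.
That theory is insensitive to completion at the augmentation ideal of the
representation ring, and it does not recover equivariant $K$-theory.

The purpose of this paper is to show that no hypothesis on the group is needed.
To state the result we fix some terminology. Call a stack \emph{basic} if it is of
finite type over a noetherian ring, has affine stabilizers, and has the resolution
property. An \emph{affine bundle} is a torsor under a vector bundle. For a basic
stack $\X$ let $\Sm_\X$ be the category of smooth quasi-projective $\X$-stacks. Let
$\HH(\X)$ be the $\infty$-category of Nisnevich sheaves on $\Sm_\X$ that invert affine
bundles. Let $\SH(\X)$ be obtained from the pointed objects $\HH_\bullet(\X)$ by
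inverting the spheres $T^V=V/(V-0)$ of all vector bundles $V$ on $\X$. These are the
definitions of~\cite{H1}, with the hypothesis on the group left out.

\begin{theorem}\label{main}
Let $\X$ be a basic stack.
\begin{enumerate}
\item \textup{(Purity)} Let $Z\hookrightarrow Y$ be a closed immersion in $\Sm_\X$ with
normal bundle $N$. Deformation to the normal cone gives an equivalence
$Y/(Y-Z)\simeq N/(N-Z)$ in $\HH_\bullet(\X)$.
\item \textup{(Gluing)} Let $i:\Z\hookrightarrow\X$ be a closed immersion with open
complement $j:\U\hookrightarrow\X$. Then $i_*:\HH(\Z)\to\HH(\X)$ is fully faithful, and for
every $F\in\HH(\X)$ the following square is cocartesian:
$$\xymatrix{j_\sharp j^*F\ar[r]\ar[d]&F\ar[d]\\ \U\ar[r]&i_*i^*F.}$$
\item \textup{(Six operations)} On the basic stacks of finite type over any given
noetherian ring, $\SH$ extends to a six-functor formalism in which the adjunction
$(f_!,f^!)$ is defined for quasi-projective $f$. The functor $f_!$ commutes with
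arbitrary base change and satisfies the projection formula. One has $f_!\simeq f_*$ if
$f$ is projective, and $f^!\simeq T^{T_f}\wedge f^*$ if $f$ is smooth with tangent bundle
$T_f$. For $i$ and $j$ as in \textup{(2)} there is a cofiber sequence
$j_!j^*\to\id\to i_*i^*$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{groups}
Let $G$ be a flat affine group scheme of finite type over a field or a Dedekind
domain. Then Theorem~\ref{main} holds for the categories $\HH^G(X)=\HH([X/G])$ and
$\SH^G(X)=\SH([X/G])$, where $X$ runs over the $G$-quasi-projective $G$-schemes.
\end{corollary}

Thus $\SH^{\GL_n}$ has the six operations over $\FF_p$ and over $\ZZ$. The categories depend
only on the stack, so $\SH^G(G\times^HX)\simeq\SH^H(X)$ for a subgroup $H$ such as a Borel
subgroup. Atiyah duality and blow-up descent follow as well
(Corollary~\ref{duality}). The next theorem shows that the theory is the genuine
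one. For $\X=BG$ over a field it gives the whole representation ring of $G$.

\begin{theorem}\label{Ktheory}
Let $\X$ be a regular basic stack. There is a commutative ring $\KGL\in\SH(\X)$ with
$$\map(\Sigma^\infty Y_+,\KGL)\simeq K(Y),\qquad \map(f_!\one,\KGL)\simeq G(\Z)$$
for every $Y\in\Sm_\X$ and every quasi-projective $f:\Z\to\X$. Here $K$ and $G$ denote
the $K$-theory of vector bundles and of coherent sheaves.
\end{theorem}

It is worth seeing where the difficulty lies. The proofs of purity and gluing, like
the geometric lemmas in~\cite[Section~4]{GNP}, rest on lifting sections over
henselian schemes. Linear reductivity is what makes such lifting equivariant.
Without it the lifting statement is false. Let $k$ have characteristic $p$, let
$S=\Spec k[[u]]$, and let a generator of $\ZZ/p$ act on $\A^1_S$ by $x\mapsto x+u$. Every point
of the closed fiber is fixed, and yet there is no invariant section.

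We do not try to repair the lifting statements. Instead we change the stack within
its homotopy type until the offending stabilizers are gone. Recall that an affine
algebraic group over a field is \emph{nice} if it is an extension of a finite
\'etale group of invertible order by a group of multiplicative type. Nice groups are
linearly reductive.

\begin{theorem}[Moving lemma]\label{moving}
Let $p$ be a prime and let $\X$ be a basic stack over $\ZZ_{(p)}$. There is an affine
bundle $\X'\to\X$ such that
\begin{enumerate}
\item $\X'$ is affine over $B\GL_n$ for some $n$;
\item the points of characteristic $p$ of $\X'$ lie in an open substack all of whose
stabilizers are nice.
\end{enumerate}
\end{theorem}

In particular, every basic stack of characteristic $p$ is homotopy equivalent to a
stack with linearly reductive stabilizers. Here is the simplest non-abelian case.
In characteristic $2$, the $2\times2$ matrices of trace $1$ form an affine bundle over
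$B\GL_2$, the action being conjugation. The characteristic polynomial $x^2+x+d$ of
such a matrix is always separable. So every stabilizer is a torus.

Theorem~\ref{moving} is combined with the local structure theorem of Alper, Hall,
Halpern-Leistner and Rydh~\cite{AHHR}. The outcome is the following statement, whose
terms are defined in Section~\ref{s:cover}.

\begin{theorem}\label{cover}
Every basic stack has a covering by tame stacks.
\end{theorem}

Coverings are built from affine bundles, Nisnevich covers and localizations at
primes. Pullback along a covering is conservative and commutes with the functors in
Theorem~\ref{main}. On tame stacks that theorem is Hoyois's, and we use his result
as it stands. This is how Theorem~\ref{main} is obtained in Section~\ref{s:proof}.
Theorem~\ref{Ktheory} is proved in Section~\ref{s:K}. Appendix~A treats localization at
a prime. Appendix~B shows that inverting affine bundles is not a choice: it is forced
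in any stable $\A^1$-invariant theory with gluing.

The use of affine bundles to make a morphism affine is due to Jouanolou and
Thomason, and its equivariant form to Hoyois~\cite[Proposition~2.20]{H1}. That wild
groups can be homotopically invisible goes back to the contractibility of the
\'etale classifying space of $\ZZ/p$ in characteristic $p$~\cite[\S4.3]{MV}. Our
construction was suggested by the projectivity of the Steinberg module over
Frobenius kernels~\cite[II.10]{Ja}, although we do not use that fact. We do not
construct equivariant framed motives here, and we prove nothing about stacks
without the resolution property.

In what follows a \emph{stack} is an algebraic stack of finite type over some noetherian
ring. Morphisms of stacks need not be representable or of finite type. We write
$\X_{(p)}=\X\otimes\ZZ_{(p)}$ and $\X_\QQ=\X\otimes\QQ$. Vector bundles are identified with their
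total spaces, and $\PP(V)$ is the bundle of lines in $V$. Categories are
$\infty$-categories, $\map$ is the mapping spectrum, and $\one$ is the monoidal unit.

\section{Basic stacks}\label{s:basic}

A stack has the \emph{resolution property} if every coherent sheaf on it is a quotient
of a vector bundle. By the theorem of Totaro and Gross~\cite{To,Gr}, a stack is basic
if and only if it has a quasi-affine morphism to $B\GL_n$ for some $n$. In particular,
basic stacks have affine diagonal, and a stack affine over a basic stack is basic.

\begin{definition}
A morphism $\Y\to\X$ is \emph{quasi-projective} (respectively \emph{projective}) if it
factors through an immersion (respectively a closed immersion) into $\PP(V)$ for a
vector bundle $V$ on $\X$.
\end{definition}

We use the following standard consequences of the resolution property; see
\cite[Section~2]{H1}, with $G=\GL_n$. Over a basic stack, quasi-affine morphisms of
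finite type are quasi-projective and blow-ups are projective. Both classes of
morphisms are stable under composition and base change. A stack quasi-projective
over a basic stack is basic.

\begin{example}\label{ex:BG}
Let $G$ be a flat affine group scheme of finite type over a field or a Dedekind
domain. Then $BG$ has the resolution property by Thomason~\cite[Section~2]{T1}. Hence
$[X/G]$ is basic whenever $X$ is $G$-quasi-projective, that is, whenever
$[X/G]\to BG$ is quasi-projective.
\end{example}

\begin{lemma}[Jouanolou--Thomason]\label{jouanolou}
Let $\X$ be basic and let $\Y\to\X$ be quasi-projective. There is an affine bundle
$\Y'\to\Y$ such that $\Y'$ is affine over $\X$.
\end{lemma}

\begin{proof}
Take a projective compactification of $\Y$ over $\X$ and blow up the boundary. Then
$\Y$ is the complement of a Cartier divisor in a projective $\X$-stack. So there is an
affine morphism $\Y\to\PP(V)$ for some $V$. The retractions of $V$ onto the tautological
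line form an affine bundle over $\PP(V)$. Its total space is the stack of idempotents
of rank one in $\mathrm{End}(V)$, which is affine over $\X$. Pull this bundle back to $\Y$.
\end{proof}

\begin{lemma}\label{summand}
Let $\X$ be basic, let $f:\Y\to\X$ be quasi-projective or affine, and let $V$ be a vector
bundle on $\Y$. There are a composite of affine bundles $\pi:\Y'\to\Y$ and a vector bundle
$E$ on $\X$ such that $\pi^*V$ is a direct summand of $\pi^*f^*E$.
\end{lemma}

\begin{proof}
By Lemma~\ref{jouanolou} we may suppose that $f$ is affine. Then $f^*f_*V\to V$ is
surjective. The sheaf $f_*V$ is the union of its coherent subsheaves, and each of them
is a quotient of a vector bundle. So there is a surjection $f^*E\to V$. Its splittings
form an affine bundle over $\Y$.
\end{proof}

\section{The categories $\HH(\X)$ and $\SH(\X)$}\label{s:cat}

All stacks in this section are basic. A \emph{Nisnevich square} in $\Sm_\X$ is the
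cartesian square formed by an open immersion $U\hookrightarrow Y$ and an \'etale morphism
$Y'\to Y$ which is an isomorphism over $(Y-U)_{\mathrm{red}}$.

\begin{definition}\label{def:H}
The category $\HH(\X)$ consists of the presheaves of spaces $F$ on $\Sm_\X$ such that
$F(\emptyset)$ is contractible, $F$ takes Nisnevich squares to cartesian squares, and $F$
takes affine bundles to equivalences. The presentably symmetric monoidal category
$\SH(\X)$ is the formal inversion~\cite{Ro} of the objects $T^V$ in $\HH_\bullet(\X)$, where
$V$ runs over the vector bundles on $\X$.
\end{definition}

Since $T^1\simeq S^1\wedge\Gm$, the category $\SH(\X)$ is stable. The cyclic permutation of
$V^{\oplus3}$ is a product of elementary matrices in $\mathrm{SL}_3(\ZZ)$, so it acts trivially
on $(T^V)^{\wedge3}$. Therefore $\SH(\X)$ is an iterated limit of copies of $\HH_\bullet(\X)$
along the functors $\Omega^V=\uHom(T^V,-)$; see \cite{Ro} and \cite[Section~6.1]{H1}. It is
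generated by the compact objects $T^{-V}\wedge\Sigma^\infty Y_+$.

Base change along any morphism $f:\Y\to\X$ preserves products, Nisnevich squares and
affine bundles. So it induces symmetric monoidal functors $f^*$ on $\HH$ and $\SH$, with
right adjoints $f_*$. On $\SH$ the functor $f_*$ preserves colimits, because $f^*$
preserves the compact generators.

Suppose that $f$ is smooth and quasi-projective. Composition with $f$ is left adjoint
to base change, and it also preserves Nisnevich squares and affine bundles. Hence, on
$\HH$ and $\HH_\bullet$, the functor $f^*$ is restriction along $\Sm_\Y\to\Sm_\X$ and has a left
adjoint $f_\sharp$. Checking on representable objects shows that $f_\sharp$ commutes with
arbitrary base change and satisfies the projection formula. The next lemma passes
these properties to $\SH$.

\begin{lemma}\label{spheres}
If $f:\Y\to\X$ is quasi-projective or affine, then the functor
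$$\HH_\bullet(\Y)\otimes_{\HH_\bullet(\X)}\SH(\X)\to\SH(\Y)$$
is an equivalence.
\end{lemma}

\begin{proof}
Write $\SH'(\Y)$ for the source. It is obtained from $\HH_\bullet(\Y)$ by inverting the spheres
that come from $\X$. We must show that $T^V$ is invertible in $\SH'(\Y)$ for every vector
bundle $V$ on $\Y$. Choose $\pi:\Y'\to\Y$ as in Lemma~\ref{summand}. Then $\pi^*T^V$ is invertible
in $\SH'(\Y')$, because it is a tensor factor of $\pi^*f^*T^E$.

The adjunction $(\pi_\sharp,\pi^*)$ is $\HH_\bullet(\Y)$-linear, so it extends to $\SH'$ together with
its projection formula. It follows that $\pi^*$ commutes with $\uHom$. It also follows
that $\pi_\sharp\pi^*\simeq\pi_\sharp\one\wedge(-)\simeq\id$, so $\pi^*$ is conservative. Thus the evaluation
$\uHom(T^V,\one)\wedge T^V\to\one$ is an equivalence, as it becomes one after applying $\pi^*$.
\end{proof}

\begin{corollary}\label{formal}
\begin{enumerate}
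\item Let $f$ be smooth and quasi-projective. Then $f^*$ has a left adjoint $f_\sharp$ on
$\SH$ which commutes with $\Sigma^\infty$ and with arbitrary base change, and satisfies the
projection formula. On both $\HH$ and $\SH$, base change along $f$ commutes with $g_*$ for
every morphism $g$.
\item Let $\Y\to\X$ be quasi-projective or affine. The functors
$$\omega_V=\Omega^\infty(T^V\wedge-):\SH(\Y)\to\HH_\bullet(\Y),$$
with $V$ a vector bundle on $\X$, are jointly conservative. They commute with smooth
pullbacks and with direct images along quasi-projective morphisms.
\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma~\ref{spheres}, $f_\sharp$ is obtained by extension of scalars, and $\SH(\Y)$ is generated
by the objects $T^{-V}\wedge\Sigma^\infty Y_+$ with $V$ coming from $\X$. Base change and the projection
formula are checked on these generators. The generation statement also gives the
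joint conservativity. The remaining assertions follow by passing to right adjoints.
\end{proof}

\section{Geometric lemmas}\label{s:geom}

This section contains two lemmas on group schemes. The first shows that in
characteristic $p$ there are only two obstructions to being nice.

\begin{lemma}\label{nice}
Let $H$ be a closed subgroup scheme of $\GL_n$ over an algebraically closed field $K$.
\begin{enumerate}
\item Suppose that $K$ has characteristic $p$ and that $H$ has no subgroup isomorphic
to $\ZZ/p$ or $\alpha_p$. Then $H$ is nice, and $\Lie H$ contains no non-zero nilpotent matrix.
\item Suppose that $K$ has characteristic zero and that $\Lie H$ contains no non-zero
nilpotent matrix. Then $H$ is nice.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) An infinitesimal group over $K$ without a subgroup $\alpha_p$ is diagonalizable
\cite[IV, \S3, 3.7]{DG}. So all Frobenius kernels of $H$ are diagonalizable. They are
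schematically dense in $H^0$, hence $H^0$ is commutative. It is therefore the product of
a diagonalizable group and a connected unipotent group. The Frobenius kernel of the
second factor is both unipotent and diagonalizable, so that factor is trivial. Thus
$H^0$ is diagonalizable, and $\Lie H$ consists of semisimple matrices.

Suppose that $h\in H(K)$ maps to an element of order $p$ in $H/H^0$. Jordan decomposition
is preserved by homomorphisms, so the unipotent part of $h$ is not $1$. A power of it
has order $p$, which is excluded. Hence $H/H^0$ has order prime to $p$.

(2) The logarithm of a unipotent element of $H(K)$ lies in $\Lie H$. So all elements of
$H(K)$ are semisimple, and $H^0$ is a torus.
\end{proof}

The two obstructions move in a bounded family.

\begin{notation}\label{family}
Let $\mathcal N$ be the $\FF_p$-scheme of non-zero $n\times n$ matrices $t$ with $t^p=0$. It is of
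finite type. A point $t\in\mathcal N(R)$ gives two homomorphisms over $R$:
$$\ZZ/p\to\GL_n,\quad 1\mapsto 1+t,\qquad\qquad
\alpha_p\to\GL_n,\quad a\mapsto\sum_{i<p}\frac{(at)^i}{i!}.$$
They are injective on all fibers, because $t\neq0$ and $\ZZ/p$ and $\alpha_p$ are simple. By
Nakayama's lemma they are closed immersions. We call their images the
\emph{subgroups attached to $t$}. Over a field, every subgroup of $\GL_n$ isomorphic to
$\ZZ/p$ or $\alpha_p$ is attached to some $t$.

For either of the two groups $H$, a representation of $H$ over $R$ is the same as a
module over $R[\tau]/(\tau^p)$, and the trivial representations are those killed by $\tau$.
For $\ZZ/p$ the operator $\tau$ is the generator minus $1$. For $\alpha_p$ it is the generator of
the Lie algebra. In both cases $\OO(H)$ is a free $R[\tau]/(\tau^p)$-module of rank one.
\end{notation}

\begin{lemma}\label{primitive}
Let $t\in\mathcal N(R)$, and let $H$ be one of the subgroups attached to $t$. Let $H$ act on
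$\OO(\GL_{n,R})$ by left translation. Then $1=\tau\varphi$ for some $\varphi\in\OO(\GL_{n,R})$.
\end{lemma}

\begin{proof}
Put $C'=\OO(\GL_{n,R})$, and let $C\subset C'$ be the ring of $H$-invariants. The finite locally
free group $H$ acts freely, so $\Spec C'\to\Spec C$ is an $H$-torsor \cite[III, \S2]{DG}. Thus
$C'$ is faithfully flat over $C$, and $C'\otimes_CC'\cong C'\otimes_R\OO(H)$. Here $\tau$ acts on the
second factor on each side. On a free $C'[\tau]/(\tau^p)$-module the kernel of $\tau$ is
contained in its image. Since $\tau$ is $C$-linear, faithful flatness gives the same
inclusion on $C'$. Finally, $\tau1=0$.
\end{proof}

\section{Moving lemma}\label{s:moving}

A linearly reductive group has an invariant mean, that is, an invariant linear form
on its regular functions which takes $1$ to $1$. In general we consider the space of
all means, invariant or not, on a large finite part of $\OO(\GL_n)$.

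\begin{construction}
For $d\geq0$ let
$$W_d={\det}^{-d}\cdot\ZZ[x_{ij}]_{\leq(n+1)d}\ \subset\ \OO(\GL_{n,\ZZ}),$$
where the subscript bounds the total degree. This is a free module of finite rank.
It is stable under left translation and contains $1$. The $W_d$ increase with $d$ and
exhaust $\OO(\GL_{n,\ZZ})$. For every ring $R$ the map $W_d\otimes R\to\OO(\GL_{n,R})$ is injective,
because $\det$ is not a zero divisor in $R[x_{ij}]$. Set
$$A_d=\{\lambda\in W_d^\vee\mid\lambda(1)=1\}.$$
Evaluation at the identity matrix is a point of $A_d$ over $\ZZ$. Hence $A_d$ is a
$\GL_n$-equivariant torsor under $(W_d/\ZZ\cdot1)^\vee$. In other words, $[A_d/\GL_n]\to B\GL_n$ is an
affine bundle.
\end{construction}

\begin{proposition}\label{nofixed}
Given $n$ and $p$, there is an integer $d$ such that no geometric point of $A_d$ of
characteristic $p$ is fixed by a subgroup of $\GL_n$ isomorphic to $\ZZ/p$ or $\alpha_p$.
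\end{proposition}

\begin{proof}
Cover $\mathcal N$ by finitely many affine open subschemes $\Spec R$. For each of them, and for
each of the two subgroups attached to the tautological point, choose $\varphi$ as in
Lemma~\ref{primitive}. Take $d$ so large that each of these finitely many functions lies
in the corresponding $W_d\otimes R$. The equalities $1=\tau\varphi$ then hold in $W_d\otimes R$, and they
persist after any base change.

Now let $K$ be a field of characteristic $p$, and let $H\subset\GL_{n,K}$ be isomorphic to $\ZZ/p$ or
$\alpha_p$. It is attached to a $K$-point of one of the schemes $\Spec R$. So $1=\tau\varphi$ for some
$\varphi\in W_d\otimes K$. A point $\lambda\in A_d(K)$ fixed by $H$ is an $H$-equivariant map from
$W_d\otimes K$ to the trivial representation. This gives
$1=\lambda(1)=\tau\lambda(\varphi)=0$, a contradiction.
\end{proof}

\begin{proposition}\label{open}
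For $d$ as in Proposition~\ref{nofixed}, there is an invariant open subscheme
$A^\circ\subset A_d\otimes\ZZ_{(p)}$ which contains the fiber over $\FF_p$ and has nice stabilizers.
\end{proposition}

\begin{proof}
Write $A=A_d\otimes\ZZ_{(p)}$, and let $M_n$ be the space of matrices. Consider the pairs
$(\lambda,[x])\in A\times\PP(M_n)$ such that $x^n=0$ and $x$ annihilates $\lambda$ under the action of the
Lie algebra on $W_d^\vee$. They form a closed invariant subset. Its image in $A$ is closed
and invariant. Let $A^\circ$ be the complement of this image. A geometric point lies in
$A^\circ$ exactly when the Lie algebra of its stabilizer contains no non-zero nilpotent
matrix.

By Proposition~\ref{nofixed} and Lemma~\ref{nice}(1), the points of characteristic $p$ lie
in $A^\circ$ and have nice stabilizers. By Lemma~\ref{nice}(2), the points of characteristic
zero in $A^\circ$ have nice stabilizers too.
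\end{proof}

\begin{proof}[Proof of Theorem~\ref{moving}]
Let $\X$ be of finite type over a noetherian $\ZZ_{(p)}$-algebra $R$. Choose a quasi-affine
morphism $\X\to B\GL_{n,R}$. It is of finite type, hence quasi-projective. By
Lemma~\ref{jouanolou} there is an affine bundle $\X_1\to\X$ with $\X_1$ affine over $B\GL_n$. Put
$$\X'=\X_1\times_{B\GL_n}[A_d/\GL_n],$$
with $d$ as in Proposition~\ref{nofixed}. This is the fiber product of two affine bundles
over $\X$, so it is an affine bundle over $\X$. It is affine over $B\GL_n$.

The morphism $\X'\to[A_d/\GL_n]$ is representable, and subgroups of nice groups are nice.
So the preimage of $[A^\circ/\GL_n]$ is an open substack as required in (2).
\end{proof}

\begin{remark}
Theorem~\ref{moving} has no analogue that treats all primes at once. An affine bundle
over $B\GL_{2,\ZZ}$ is given by an extension of representations. The extension splits over
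$\QQ$, hence over some $\ZZ[1/m]$. So the bundle has a point with stabilizer $\GL_2$ in every
characteristic not dividing $m$. This is why localizations at primes are allowed in
the next section.
\end{remark}

\section{Coverings by tame stacks}\label{s:cover}

\begin{definition}
A stack is \emph{tame} if it has the form $[U/Q]$ for the following data: a noetherian
affine scheme $B$, a flat linearly reductive closed subgroup $Q\subset\GL_{m,B}$, and an affine
$Q$-scheme $U$ of finite type over $B$.
\end{definition}

In this situation $\GL_m/Q$ is affine by Matsushima's theorem \cite[Section~12]{Al}. So the
classifying stack of $Q$ and the stack $[U/Q]$ are basic, and $Q$ is a tame group over $B$
in the sense of~\cite{H1}.

\begin{definition}
Let $\X$ be a basic stack. An \emph{elementary covering} of $\X$ is a family of one of the
following kinds:
\begin{itemize}
\item[(a)] a single affine bundle $\X'\to\X$;
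\item[(b)] a \emph{Nisnevich cover}, that is, a finite family of quasi-projective \'etale
morphisms for which there are open substacks
$\emptyset=\X_0\subset\X_1\subset\dots\subset\X_r=\X$ such that the coproduct of the family has a section
over each $(\X_s-\X_{s-1})_{\mathrm{red}}$;
\item[(c)] the family $\X_{(p)}\to\X$, where $p$ runs over all primes.
\end{itemize}
A \emph{covering} is a family obtained by composing elementary coverings.
\end{definition}

Coverings are stable under base change.

\begin{proposition}\label{detect}
Let $\{g_a:\W_a\to\X\}$ be a covering. On $\HH$, on $\HH_\bullet$ and on $\SH$, the functors $g_a^*$ are
jointly conservative. Base change along $g_a$ commutes with colimits, with tensor
products, and with $f^*$ and $f_*$ for quasi-projective $f$. It also commutes with $f_\sharp$ when
$f$ is smooth and quasi-projective.
\end{proposition}

\begin{proof}
We may assume that the covering is elementary. Only conservativity and the
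commutation with $f_*$ need an argument. For kind (c) both are proved in
Lemma~\ref{continuity}. For kinds (a) and (b) the morphisms are smooth. By
Corollary~\ref{formal} it then remains to prove conservativity on $\HH$.

Let $\alpha:F\to F'$ be a morphism in $\HH(\X)$ with all $g_a^*\alpha$ invertible. In case (a) we have
$F(Y)\simeq F(Y\times_\X\X')$ for every $Y\in\Sm_\X$, and similarly for $F'$. So $\alpha$ is invertible.

In case (b) let $\W\to\X$ be the coproduct of the family. Then $\alpha$ is an equivalence on
every $Y\in\Sm_\X$ that maps to $\W$. We show by induction on $s$ that it is an equivalence on
every $Y$ that maps to $\X_s$. The given section over $\Z_s=(\X_s-\X_{s-1})_{\mathrm{red}}$ is open and
closed in $\W\times_\X\Z_s$. Remove its complement in $\W\times_\X\Z_s$ from $\W\times_\X\X_s$. We obtain an
\'etale morphism $\mathcal V\to\X_s$ which factors through $\W$ and is an isomorphism over $\Z_s$.
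Together with $\X_{s-1}\subset\X_s$ it forms a Nisnevich square. Pull this square back to $Y$.
The map $\alpha$ is an equivalence at three of its corners, hence also at $Y$.
\end{proof}

We need the following local structure theorem. It is \cite[Theorem~1.9]{AHHR}; for the
description of Nisnevich covers by chains of open substacks see \cite[Section~2]{HK}.

\begin{theorem}[Alper--Hall--Halpern-Leistner--Rydh]\label{local}
Let $\X$ be a stack with affine diagonal and nice stabilizers. There is an affine
Nisnevich cover $\W\to\X$ such that $\W$ has an affine morphism to $B_SQ$. Here $S$ is an affine
scheme and $Q\subset\GL_{m,S}$ is a nice, in particular flat and linearly reductive, closed
subgroup scheme.
\end{theorem}

The stack $\W$ in this theorem is tame. Indeed, it is noetherian and cohomologically
affine, so $B=\Spec\Gamma(\W,\OO)$ is noetherian \cite[Theorem~4.16]{Al}. The morphism $\W\to S$ factors
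through $B$, and $\W\to B_BQ$ is still affine. If $\W$ is of finite type over $R$, then $B$ is an
$R$-scheme, so $\W$ is of finite type over $B$.

\begin{proof}[Proof of Theorem~\ref{cover}]
Using a covering of kind (c), we may assume that $\X$ is of finite type over a noetherian
$\ZZ_{(p)}$-algebra $R$. Let $\X'\to\X$ be the affine bundle of Theorem~\ref{moving}, and let
$\X''\subset\X'$ be the open substack in part (2) of that theorem. The open substacks
$\X'_\QQ=\X'[1/p]$ and $\X''$ cover $\X'$, so they form a covering of kind (b).

The stack $\X'_\QQ$ is affine and of finite type over $B\GL_{n,R\otimes\QQ}$. It is tame, because
$\GL_n$ is linearly reductive over a $\QQ$-algebra. The stack $\X''$ has a Nisnevich cover by a
tame stack, by Theorem~\ref{local}.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s:proof}

For a basic stack $\X$ consider the following three assertions. In each of them all
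stacks range over the quasi-projective $\X$-stacks.

\begin{itemize}
\item[(P)] Let $Z\hookrightarrow Y$ be a closed immersion of smooth quasi-projective $\Y$-stacks, with
normal bundle $N$. Let $D\to\A^1$ be its deformation to the normal cone. Then the
inclusions of the fibers over $1$ and $0$ induce equivalences in $\HH_\bullet(\Y)$:
$$Y/(Y-Z)\longrightarrow D/(D-Z\times\A^1)\longleftarrow N/(N-Z).$$
\item[(G)] Let $i$ be a closed immersion with open complement $j$. Then $i^*i_*\to\id$ is
invertible on $\HH$ and on $\SH$. The square of Theorem~\ref{main}(2) is cocartesian, and
$j_\sharp j^*\to\id\to i_*i^*$ is a cofiber sequence on $\SH$.
\item[(E)] Let $q$ be projective. Then $q_*$ satisfies the projection formula on $\SH$. For a
cartesian square
$$\xymatrix{\Z'\ar[r]^{g'}\ar[d]_{q'}&\Z\ar[d]^q\\ \Y'\ar[r]^g&\Y}$$
with $g$ smooth, the exchange transformation $g_\sharp q'_*\to q_*g'_\sharp$ is invertible on $\SH$.
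\end{itemize}

\begin{theorem}[Hoyois]\label{hoyois}
Assertions \textup{(P)}, \textup{(G)} and \textup{(E)} hold when $\X$ is tame.
\end{theorem}

See \cite[Theorems~3.23 and~4.18, and Section~6]{H1}. For $\X=[U/Q]$ our categories agree
with those of~\cite{H1}, for two reasons. First, the site used there also contains
schemes which are $Q$-quasi-projective only Nisnevich locally on $B$. Each of them has a
Nisnevich cover whose \v Cech nerve lies in our site, so the sheaves are the same
\cite[Lemma~C.3]{H2}. Second, all spheres $T^V$ are invertible in Hoyois's stable category
\cite[Corollary~6.7]{H1}.

\begin{proposition}\label{PGE}
Assertions \textup{(P)}, \textup{(G)} and \textup{(E)} hold for every basic stack $\X$.
\end{proposition}

\begin{proof}
Each assertion says that a canonical morphism in $\HH(\Y)$, $\HH_\bullet(\Y)$ or $\SH(\Y)$ is
invertible, for some quasi-projective $\X$-stack $\Y$. In (G) and (E) this morphism is built
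from colimits, tensor products, the functors $f^*$, $f_*$, $f_\sharp$ for quasi-projective $f$, and
their units and counits. In (P) it is induced by morphisms of smooth stacks whose
formation commutes with flat base change.

Choose a covering $\{\W_a\to\X\}$ by tame stacks (Theorem~\ref{cover}). By
Proposition~\ref{detect}, pullback to $\Y\times_\X\W_a$ carries our morphism to the corresponding
canonical morphism over $\W_a$. The latter is invertible by Theorem~\ref{hoyois}. The stacks
$\Y\times_\X\W_a$ form a covering of $\Y$, so these pullbacks are jointly conservative.
\end{proof}

What remains is formal, and follows the pattern of \cite{Ay,CD,H1}. We give the details,
because base change is needed along morphisms that are not representable.

\begin{lemma}\label{thom}
Let $f:\Y\to\X$ be smooth and quasi-projective, and let $s$ be a section of $f$ with normal
bundle $N$. Then $f_\sharp s_*\simeq T^N\wedge(-)$ on $\SH(\X)$. In particular $f_\sharp s_*$ is an equivalence.
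\end{lemma}

\begin{proof}
Apply the cofiber sequence of (G) to $f^*E$ and use the projection formula for $f_\sharp$. This
gives $f_\sharp s_*E\simeq\Y/(\Y-s(\X))\wedge E$. Now use (P).
\end{proof}

\begin{lemma}\label{basechange}
Let $q:\Y\to\X$ be projective, and let $h:\X'\to\X$ be any morphism of basic stacks. Then the
exchange transformation $h^*q_*\to q'_*h'^*$ is invertible on $\SH$, where $q'$ and $h'$ are the
base changes of $q$ and $h$.
\end{lemma}

\begin{proof}
Suppose first that $q$ is a closed immersion. Both sides vanish on the open complement
of $q'$. The transformation is invertible after applying $q'^*$, since $q^*q_*\simeq\id$ and
$q'^*q'_*\simeq\id$. By (G) it is invertible.

It remains to treat $q:\PP(V)\to\X$. Let $q_1,q_2$ be the projections of $\PP(V)\times_\X\PP(V)$, and
let $\delta$ be the diagonal. By (E) there is an equivalence
$$q_\sharp\simeq q_\sharp q_{2*}\delta_*\xrightarrow{\ \sim\ }q_*q_{1\sharp}\delta_*,$$
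and similarly for $q'$. Exchange transformations are compatible with pasting, so these
two equivalences fit into a commutative diagram
$$\xymatrix{
q'_\sharp h'^*\ar[rr]^{\sim}\ar[d]&&q'_*q'_{1\sharp}\delta'_*h'^*\ar[d]\\
h^*q_\sharp\ar[r]^-{\sim}&h^*q_*q_{1\sharp}\delta_*\ar[r]&q'_*h'^*q_{1\sharp}\delta_*.}$$
The left vertical arrow is base change for $q_\sharp$. The right vertical arrow is formed from
base change for $q_{1\sharp}$ and the inverse of base change for the closed immersion $\delta$. Both
are invertible. Hence so is the remaining arrow, which is the exchange transformation
for $q_*$ composed with $q_{1\sharp}\delta_*$. The functor $q_{1\sharp}\delta_*$ is an equivalence by
Lemma~\ref{thom}, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Parts (1) and (2) are contained in Proposition~\ref{PGE}.

For (3) we use the construction of Liu and Zheng~\cite{LZ}, in the form of
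\cite[Proposition~3.3.3]{HM}. In our setting it says the following. Suppose that
\begin{itemize}
\item[$\diamond$] the functors $j_\sharp$ for open immersions and $q_*$ for projective morphisms commute with
base change and satisfy the projection formula;
\item[$\diamond$] the exchange transformations $j_\sharp q'_*\to q_*j'_\sharp$ are invertible.
\end{itemize}
Then $\SH$ extends to a lax symmetric monoidal functor on the category of correspondences,
with $f_!=q_*j_\sharp$ for every quasi-projective morphism $f=qj$. Such an extension encodes
base change and the projection formula for $f_!$. The hypotheses hold by
Corollary~\ref{formal}, Lemma~\ref{basechange} and (E). The functor $f_!$ preserves colimits, so it
has a right adjoint $f^!$. The cofiber sequence $j_!j^*\to\id\to i_*i^*$ is part of (G).

Finally let $f$ be smooth, with projections $f_1,f_2$ of its fiber square and diagonal $\delta$.
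For a quasi-projective morphism $u$ and a smooth morphism $g$ with the same target, we
have $g_\sharp u'_!\simeq u_!g'_\sharp$. This is clear when $u$ is an open immersion, and it is (E) when
$u$ is projective. Combining this with Lemma~\ref{thom}, we obtain
$$f_\sharp\simeq f_\sharp f_{2!}\delta_!\simeq f_!f_{1\sharp}\delta_*\simeq f_!(T^{T_f}\wedge-).$$
Passing to right adjoints gives $f^!\simeq T^{T_f}\wedge f^*$.
\end{proof}

Corollary~\ref{groups} now follows from Example~\ref{ex:BG}.

\begin{corollary}\label{duality}
Let $\X$ be a basic stack.
\begin{enumerate}
\item If $f:Y\to\X$ is smooth and projective, then $\Sigma^\infty Y_+$ is dualizable in $\SH(\X)$, with
dual $f_\sharp T^{-T_f}$.
\item Let $q:\X'\to\X$ be projective and an isomorphism outside a closed substack $\Z$. For
every $E\in\SH(\X)$, the functor $\Y\mapsto\map(\one_\Y,E_\Y)$ takes the square formed by $q^{-1}(\Z)$,
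$\X'$, $\Z$ and $\X$ to a cartesian square.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) For every $E$ we have $\uHom(\Sigma^\infty Y_+,E)\simeq f_*f^*E\simeq f_*\one\wedge E$, and
$f_*\one\simeq f_\sharp T^{-T_f}$.

(2) Consider the square in $\SH(\X)$ formed by the direct images of the four pullbacks of $E$.
By Lemma~\ref{basechange} it becomes cartesian after restriction to $\Z$ and after restriction
to $\X-\Z$. By (G) it is cartesian.
\end{proof}

\section{Equivariant $K$-theory}\label{s:K}

Let $\X$ be a regular basic stack. We use three theorems of Thomason~\cite{T2}, for
noetherian separated schemes with an action of $\GL_n$:
\begin{itemize}
\item[$\diamond$] $G$-theory has a localization sequence for closed immersions;
\item[$\diamond$] $G$-theory inverts affine bundles;
\item[$\diamond$] $K=G$ for regular quotient stacks with the resolution property.
\end{itemize}
None of them assumes linear reductivity. The passage from a periodic ring to a motivic
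spectrum below is the one used by Hoyois~\cite{H4}.

\begin{proof}[Proof of Theorem~\ref{Ktheory}]
Let $\mathcal C$ be the category of presheaves of spectra on $\Sm_\X$ satisfying the conditions of
Definition~\ref{def:H}. Then $\SH(\X)$ is obtained from $\mathcal C$ by inverting the spheres $T^V$.
By Thomason's theorems $K$ is a commutative algebra in $\mathcal C$.

For a vector bundle $V$ on $Y\in\Sm_\X$, let $\beta_V$ be the class of the Koszul complex of the
zero section. Multiplication by $\beta_V$ is the direct image along the zero section. By the
localization sequence it is an equivalence
\begin{equation}\label{thomK}
K(Y)\xrightarrow{\ \sim\ }\mathrm{fib}\bigl(K(V)\to K(V-0)\bigr).
\end{equation}

Let $\mathcal L$ be the localization of the category of $K$-modules in $\mathcal C$ at the maps
$\beta_V:T^V\wedge M\to M$, for all modules $M$ and all vector bundles $V$ on $\X$. It is a symmetric
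monoidal localization. By~\eqref{thomK} the module $K$ is local, so it is the unit of $\mathcal L$.
The functor $\mathcal C\to\mathcal L$ takes each $T^V$ to the unit, and therefore factors through $\SH(\X)$.
Define $\KGL$ to be the image of the unit under the right adjoint $\mathcal L\to\SH(\X)$. It is a
commutative ring, and adjunction gives $\map(\Sigma^\infty Y_+,\KGL)\simeq K(Y)$. Moreover, multiplication
by $\beta_V$ is an equivalence $\KGL\to\uHom(T^V,\KGL)$ for every vector bundle $V$ on $\X$.

Next let $g:Y\to\X$ be smooth and quasi-projective, and let $V$ be a vector bundle on $Y$. We
claim that multiplication by $\beta_V$ is an equivalence $g^*\KGL\to\uHom(T^V,g^*\KGL)$. By
Lemma~\ref{spheres} it suffices to test this on the objects $T^{-E}\wedge\Sigma^\infty Y'_+$, with $E$ coming
from $\X$. Multiplication by $\beta_E$ reduces us to $E=0$, and that case is~\eqref{thomK}. Hence
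$T^V\wedge g^*\KGL\simeq g^*\KGL$.

Now factor $f$ as a closed immersion $i:\Z\to Y$ followed by a smooth quasi-projective morphism
$g:Y\to\X$. By Theorem~\ref{main} and the claim,
$$\map(f_!\one,\KGL)\simeq\map(i_*\one,T^{T_g}\wedge g^*\KGL)\simeq\map(i_*\one,g^*\KGL)
\simeq\mathrm{fib}\bigl(K(Y)\to K(Y-\Z)\bigr).$$
The last term is $G(\Z)$ by the localization sequence.
\end{proof}

\appendix
\section{}

Here we prove the continuity statement used for coverings of kind (c).

\begin{lemma}\label{continuity}
Let $\X$ be a basic stack, and let $\ell_p:\X_{(p)}\to\X$ be the projection. On $\HH$, on $\HH_\bullet$ and
on $\SH$, base change along $\ell_p$ commutes with $f_*$ for every quasi-projective $f$. The
functors $\ell_p^*$, for all primes $p$, are jointly conservative.
\end{lemma}

\begin{proof}
The stack $\X_{(p)}$ is the limit of the open substacks $\X[1/m]$, with $m$ prime to $p$, along affine
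transition maps. So the objects, morphisms, Nisnevich squares and affine bundles of
$\Sm_{\X_{(p)}}$ all descend to some $\X[1/m]$; see \cite[Appendix~B]{Ry}. In particular, every
object has the form $Y_{(p)}$ with $Y\in\Sm_\X$. The inverse image of a presheaf $F$ is given by
\begin{equation}\label{colim}
(\ell_p^*F)(Y_{(p)})=\colim_{m}F(Y[1/m]).
\end{equation}
Filtered colimits commute with finite limits. Hence this presheaf lies in $\HH(\X_{(p)})$
whenever $F$ lies in $\HH(\X)$, and \eqref{colim} computes $\ell_p^*$ on $\HH$. Since
$(f_*F)(Y)=F(Y\times_\X\Y)$ for $f:\Y\to\X$, the formula shows that $\ell_p^*$ commutes with $f_*$.

Fix $Y\in\Sm_\X$. The assignment $O\mapsto F(Y\times O)$ is a Zariski sheaf on $\Spec\ZZ$. By~\eqref{colim},
its stalk at $p$ is $(\ell_p^*F)(Y_{(p)})$ and its generic stalk is $(\ell_p^*F)(Y_\QQ)$. On a noetherian
space of finite dimension, equivalences of sheaves of spaces are detected on
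stalks~\cite[Section~7.2.4]{Lu}. This proves conservativity on $\HH$, and hence on $\HH_\bullet$.

Formula~\eqref{colim} also shows that $\ell_p^*$ commutes with $\Omega^V$ for every vector bundle $V$ on
$\X$. By Lemma~\ref{spheres}, both $\SH(\X)$ and $\SH(\X_{(p)})$ are limits along these functors. So
$\ell_p^*$ acts levelwise on spectra, that is, it commutes with the functors $\omega_V$. The stable
assertions now follow from the unstable ones by Corollary~\ref{formal}(2).
\end{proof}

\section{}

Our argument depends on inverting all affine bundles, and not only the projections
$\A^1\times Y\to Y$. We show that this cannot be avoided.

\begin{proposition}
Let $\mathcal D$ be a contravariant functor from the quasi-projective stacks over a basic stack
to symmetric monoidal stable categories, with $\mathcal D(\emptyset)=0$. Suppose that
\begin{enumerate}
\item smooth pullbacks have left adjoints which commute with base change and satisfy the
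projection formula;
\item the pullbacks to a closed substack and to its complement are jointly conservative;
\item $a_\sharp\one\to\one$ is invertible for every projection $a:\A^1\times\X\to\X$.
\end{enumerate}
Then $\pi_\sharp\one\to\one$ is invertible for every affine bundle $\pi:\mathcal A\to\X$.
\end{proposition}

\begin{proof}
By (3) and scalar multiplication, the claim holds for vector bundles. Write
$\mathcal A=\lambda^{-1}(1)$, where $\lambda:W\to\A^1\times\X$ is a surjection of vector bundles with kernel $V$. Put
$$M=\mathrm{fib}(\lambda_\sharp\one\to\one)\in\mathcal D(\A^1\times\X),\qquad
M_1=\mathrm{fib}(\pi_\sharp\one\to\one)\in\mathcal D(\X).$$
Since $W$ and $\A^1\times\X$ are vector bundles over $\X$, we have $a_\sharp M=0$. The fiber of $\lambda$ over $0$
is the vector bundle $V$, so $M$ vanishes on the zero section. By (2) we get $M\simeq j_\sharp j^*M$,
where $j$ is the inclusion of $\Gm\times\X$.

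Over $\Gm\times\X$ the morphism $\lambda$ is isomorphic to $\Gm\times\pi$. Therefore
$0=a_\sharp M\simeq(aj)_\sharp\one\otimes M_1$. The unit section of $\Gm$ exhibits $M_1$ as a retract of this
object. So $M_1=0$.
\end{proof}

\begin{example}
Let $G=\ZZ/p$ over a field $k$ of characteristic $p$, acting on $\A^1$ by translation. The stack
$[\A^1/G]$ is isomorphic to $\A^1$. It is an affine bundle over $BG$ and also over $\Spec k$. Hence
the stable homotopy groups of the sphere in $\SH^G(k)$ are the ordinary motivic ones. For
$k$ infinite and perfect they are thus computed by framed motives~\cite{GP}. By the
proposition, the same collapse takes place in every stable $\A^1$-invariant theory with
gluing. For $G=\GL_n$, on the other hand, Theorem~\ref{Ktheory} shows that the whole
representation ring survives.
\end{example}

\begin{thebibliography}{EHKSY}

\bibitem[Al]{Al} J. Alper, Good moduli spaces for Artin stacks, Ann. Inst. Fourier 63 (2013), 2349--2402.

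\bibitem[AHHR]{AHHR} J. Alper, J. Hall, D. Halpern-Leistner, D. Rydh, Artin algebraization for pairs with applications to the local structure of stacks and Ferrand pushouts, Forum Math. Sigma 12 (2024), e20.

\bibitem[Ay]{Ay} J. Ayoub, Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique, I, II, Ast\'erisque 314, 315 (2007).

\bibitem[Ch]{Ch} C. Chowdhury, Motivic homotopy theory of algebraic stacks, Ann. K-Theory 9 (2024).

\bibitem[CD]{CD} D.-C. Cisinski, F. D\'eglise, Triangulated categories of mixed motives, Springer, 2019.

\bibitem[DG]{DG} M. Demazure, P. Gabriel, Groupes alg\'ebriques, Tome I, Masson, 1970.

\bibitem[EHKSY]{EHKSY} E. Elmanto, M. Hoyois, A. A. Khan, V. Sosnilo, M. Yakerson, Motivic infinite loop spaces, Camb. J. Math. 9 (2021), 431--549.

\bibitem[GNP]{GNP} G. Garkusha, A. Neshitov, I. Panin, Framed motives of relative motivic spheres, Trans. Amer. Math. Soc. 374 (2021); arXiv:1604.02732.

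\bibitem[GP]{GP} G. Garkusha, I. Panin, Framed motives of algebraic varieties (after V.~Voevodsky), J. Amer. Math. Soc. 34 (2021), 261--313.

\bibitem[Gr]{Gr} P. Gross, Tensor generators on schemes and stacks, Algebr. Geom. 4 (2017), 501--522.

\bibitem[HK\O]{HKO} J. Heller, A. Krishna, P. A. {\O}stv{\ae}r, Motivic homotopy theory of group scheme actions, J. Topol. 8 (2015), 1202--1236.

\bibitem[HM]{HM} C. Heyer, L. Mann, 6-functor formalisms and smooth representations, arXiv:2410.13038.

\bibitem[H1]{H1} M. Hoyois, The six operations in equivariant motivic homotopy theory, Adv. Math. 305 (2017), 197--279.

\bibitem[H2]{H2} M. Hoyois, A quadratic refinement of the Grothendieck--Lefschetz--Verdier trace formula, Algebr. Geom. Topol. 14 (2014), 3603--3658.

\bibitem[H3]{H3} M. Hoyois, The localization theorem for framed motivic spaces, Compos. Math. 157 (2021), 1--11.

\bibitem[H4]{H4} M. Hoyois, Cdh descent in equivariant homotopy $K$-theory, Doc. Math. 25 (2020), 457--482.

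\bibitem[HK]{HK} M. Hoyois, A. Krishna, Vanishing theorems for the negative $K$-theory of stacks, Ann. K-Theory 4 (2019), 439--472.

\bibitem[Ja]{Ja} J. C. Jantzen, Representations of algebraic groups, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[KR]{KR} A. A. Khan, C. Ravi, Generalized cohomology theories for algebraic stacks, Adv. Math. 458 (2024), 109975.

\bibitem[LZ]{LZ} Y. Liu, W. Zheng, Enhanced six operations and base change theorem for higher Artin stacks, arXiv:1211.5948.

\bibitem[Lu]{Lu} J. Lurie, Higher topos theory, Ann. of Math. Stud. 170, Princeton Univ. Press, 2009.

\bibitem[Ma]{Ma} R. Magen, The localization theorem for the motivic homotopy theory of complex analytic stacks and other geometric settings, arXiv:2605.14470.

\bibitem[MV]{MV} F. Morel, V. Voevodsky, $\A^1$-homotopy theory of schemes, Publ. Math. IH\'ES 90 (1999), 45--143.

\bibitem[Ro]{Ro} M. Robalo, $K$-theory and the bridge from motives to noncommutative motives, Adv. Math. 269 (2015), 399--550.

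\bibitem[Ry]{Ry} D. Rydh, Noetherian approximation of algebraic spaces and stacks, J. Algebra 422 (2015), 105--147.

\bibitem[T1]{T1} R. W. Thomason, Equivariant resolution, linearization, and Hilbert's fourteenth problem over arbitrary base schemes, Adv. Math. 65 (1987), 16--34.

\bibitem[T2]{T2} R. W. Thomason, Algebraic $K$-theory of group scheme actions, in: Algebraic topology and algebraic $K$-theory, Ann. of Math. Stud. 113 (1987), 539--563.

\bibitem[To]{To} B. Totaro, The resolution property for schemes and stacks, J. Reine Angew. Math. 577 (2004), 1--22.

\bibitem[V]{V} V. Voevodsky, Notes on framed correspondences, unpublished, 2001.

\end{thebibliography}

\end{document}
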